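\documentclass[10pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hc}[1]{\mathrm{H}^{#1}_{\mathrm{c}}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\diag}{\mathrm{diag}}
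\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Cases of the non-abelian Leopoldt conjecture via geodesic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-abelian Leopoldt conjecture predicts that the eigenvariety of a group of defect $\ell$ has dimension $\dim\cW-\ell$ at its non-critical tempered cuspidal points. It is known when $\ell\le1$. We prove it at infinitely many non-dihedral points, in arbitrary defect, for inner forms of $\mathrm{PGL}_2$ over a large class of quadratic extensions of totally real fields. These include fields that are not CM, and the proof uses no Galois representations. We show that the obstructions to varying the weight, evaluated on geodesic cycles, are sums of $p$-adic regulators of tori. An integral lifting theorem for overconvergent cohomology then reduces the problem to Leopoldt's conjecture for a single torus, which we are free to choose.
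\end{abstract}

\setcounter{tocdepth}{2}
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Context}
Let $\cG$ be a reductive group over $\Q$, quasi-split at $p$, and let $\cE\to\cW$ be the eigenvariety built from its overconvergent cohomology \cite{Han}. The tempered cuspidal cohomology of $\cG$ occupies $\ell+1$ consecutive degrees, where $\ell$ is the \emph{defect}. Following Hida and Urban \cite[Conj.\ 5.7.3]{Urb}, one expects that every irreducible component of $\cE$ through a non-critical tempered cuspidal point has dimension
\begin{equation}\label{eq:NAL}
\dim\cW-\ell .
\end{equation}
This is the \emph{non-abelian Leopoldt conjecture}. It is the standing hypothesis in work on the local geometry of $\cE$, on Venkatesh's conjecture at $p$, and on $\mathcal L$-invariants \cite{HT,KR,BGW}.

Newton proved that the dimension is at least \eqref{eq:NAL}. When $\ell\geq1$, Hansen proved that it is at most $\dim\cW-1$ \cite[\S1.1]{Han}. This settles the conjecture for $\ell\le1$. Hansen's bound comes from the vanishing of cuspidal cohomology in impure weights, which yields one equation on weight space. The conjecture asks for $\ell$ independent equations.

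\subsection{Families in higher defect}\label{sec:setting}
We fix the following data.
\begin{itemize}\setlength{\itemsep}{0pt}
\item A totally real field $F_0$, and a quadratic extension $F/F_0$ with $\ell\ge1$ complex places. Write $\infty_1,\dots,\infty_\ell$ for the places of $F_0$ below them.
\item A quaternion algebra $B_0/F_0$ that is split at $\infty_1,\dots,\infty_\ell$ and above $p$, and ramified at the other real places. If $F$ is CM, we allow $B_0=M_2(F_0)$.
\item A set $\Sigma_0$ of $s\geq 1$ places $v|p$ of $F_0$, each split in $F$ and with $F_{0,v}=\Qp$. Write $\Sigma$ for the $2s$ places of $F$ above them.
\end{itemize}
Let $B=B_0\otimes_{F_0}F$, and let $\cG$ be the adjoint group over $\Q$ with $\cG(\Q)=B^\times/F^\times$. It has defect $\ell$. Let $Q\subset\cG_{/\Qp}$ be the parabolic that is the upper triangular Borel at $\Sigma$ and the whole group at the other places above $p$.

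Barrera Salazar and Williams \cite{BW} attach to $Q$ a parabolic eigenvariety $\cE^Q\to\cW^Q$, with $\dim\cW^Q=2s$; we use total cohomology and trivial base weight. If $p$ is totally split and $\Sigma$ contains every place above $p$, this is the usual eigenvariety $\cE$. For general groups and parabolics, the analogue of \eqref{eq:NAL} can fail \cite[\S5.4]{BW}.

For example, let $F_0$ be cubic, $\ell=2$, and $p$ totally split. Then $\dim\cW=6$, and the bounds above say that a non-critical cuspidal family has dimension $4$ or $5$. We show that there are families of dimension $4$.

\subsection{Methods and results}
To a tuple $k=(k_v)_{v\in\Sigma_0}$ of positive even integers we attach the weight that is $\mathrm{Sym}^{k_v}$ at both places above $v$, and trivial outside $\Sigma$. In Theorem \ref{thm:main} and Proposition \ref{prop:tori} we prove:

\begin{thmA}
Suppose that one of the following holds.
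\begin{itemize}\setlength{\itemsep}{0pt}
\item[(a)] $s>\ell(\ell-1)$.
\item[(b)] $F$ is CM, $F_0/\Q$ is abelian, $s=[F_0:\Q]$, and the finite places ramified in $B_0$ are unramified over $\Q$.
\end{itemize}
Then there is a level $K$ such that, for a set of weights $k$ of positive density, there is a non-dihedral cuspidal representation $\pi$ of $\cG(\A)$ of weight $k$ and level $K$, with a refinement $\tilde\pi$ of $Q$-non-critical slope, for which:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] every irreducible component of $\cE^Q$ through $\tilde\pi$ has dimension $\dim\cW^Q-\ell$;
\item[(ii)] at the tame level of the newform in $\pi$, the space $\cE^Q$ is smooth at $\tilde\pi$;
\item[(iii)] the $\tilde\pi$-part of the cohomology is freely generated by its lowest degree over an exterior algebra on $\ell$ derived operators at $p$.
\end{itemize}
\end{thmA}

Case (a) places no Galois-theoretic condition on $F$. Case (b) includes $\mathrm{PGL}_2$ over any CM field with abelian maximal real subfield, at any totally split prime. When $\ell=2$, the two cases together cover every $F$.

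For each $w\in\Sigma$ there is an operator $\delta_w$ of degree one on overconvergent cohomology. It is the obstruction to deforming a class to first order in the weight at $w$. The theorem follows once a product $\delta=\delta_{w_1}\cdots\delta_{w_\ell}$ is known to be non-zero on $\tilde\pi$. We find such a $\tilde\pi$ in two steps.

The first step, in \S\ref{sec:cycles}, is geometric. The locally symmetric space has dimension $3\ell$ and contains geodesic cycles of dimension $2\ell$. Two such cycles meet in a union of $\ell$-dimensional tori, and on each torus $\delta$ integrates to a $p$-adic regulator. This gives a formula (Proposition \ref{prop:formula}) of the shape
\[
\langle\delta[x],[y]\rangle\ \equiv\ \sum_{\text{tori}}(p\text{-adic regulator})\cdot(\text{exponential function of }k)
\]
modulo a high power of $p$. Distinct exponentials are linearly independent, and we show that the terms sharing one chosen exponential do not cancel. So one non-zero regulator is enough. We obtain it from the theorem of Waldschmidt--Masser in case (a), and from that of Brumer in case (b).

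This calculation takes place with torsion coefficients, because the cycles define classical classes and $\delta$ acts on overconvergent ones. The second step passes to characteristic zero. The classicality theorem of \cite{BW} lifts small slope classes, but with no bound on denominators. In Theorem \ref{thm:lift} we show that after one application of $U_p$, \emph{every} integral classical class lifts integrally, up to an error divisible by $p^{1+\min k_v}$.

\subsection{A note on assumptions}
Theorem A falls short of the full conjecture. It produces points at which \eqref{eq:NAL} holds, and does not decide the conjecture at a point given in advance.

Conditions (a) and (b) are used only to find a suitable torus (Definition \ref{def:torus}). The restriction to $\mathrm{PGL}_2(\Qp)$ at $\Sigma$ is needed in Theorem \ref{thm:lift}. Its proof uses that the largest classical slope equals the critical slope, which is false in higher rank. There is no condition on residual representations, and $p=2$ is allowed.

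\subsection{Comparison to the literature}
The relation between derived operators at $p$ and the dimension of eigenvarieties is due to Hansen--Thorne \cite{HT} and, in the ordinary case, Khare--Ronchetti \cite{KR}; both follow ideas of Venkatesh \cite{Ven}. The commutative algebra in \S\ref{sec:local} is a version of theirs. What is new here is the non-vanishing of these operators.

Over CM fields one can also approach the conjecture through Galois deformations, and Khare--Thorne \cite{KT} relate it in this way to the classical Leopoldt conjecture. Over other fields with complex places, the necessary Galois representations are not known to exist. We know of no earlier proof of \eqref{eq:NAL} at a cuspidal point with $\ell\ge2$ over such a field.

The cycles we use are those of Kudla--Millson \cite{KM}. The idea of proving non-vanishing by arranging that intersections have equal signs goes back to Millson--Raghunathan \cite{MR}. For $F$ imaginary quadratic, periods over such cycles compute non-critical adjoint $L$-values \cite{Hid}, which were interpolated by Lee \cite{Lee}. The filtration on distributions in \S\ref{sec:coeff} is the one used in the lifting theorems of Pollack--Stevens \cite{PS} and Greenberg \cite{Gre}.

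\section{Preliminaries}

\subsection{Global notation}
Write $\sigma$ for the non-trivial automorphism of $F/F_0$, acting on $B=B_0\otimes F$. Write $g\mapsto\bar g$ for quaternionic conjugation, and $B^1$ for the group of elements of reduced norm one.

The group $\cG(\R)$ is connected, and its symmetric space $X$ is a product of $\ell$ hyperbolic $3$-spaces. Our levels $K=\prod K_u\subset\cG(\A_f)$ are always Iwahori at $\Sigma$ and hyperspecial at the other places above $p$. If $K$ is neat, then
\[
S_K=\cG(\Q)\backslash (X\times\cG(\A_f))/K
\]
is an oriented manifold of dimension $3\ell$. A right $K$-module $M$ defines a local system by the relation $(g,\mu)\sim(gu,\mu|u)$, and we abbreviate $\hc{i}(S_K,M)$ to $\hc{i}(M)$. These groups are computed by a bounded complex whose terms are finite sums of copies of $M$. For non-neat levels and rational coefficients, we take invariants from a neat normal subgroup.

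\subsection{Leopoldt tori}
Let $E\subset B_0$ be a quadratic field extension of $F_0$ that splits at $\infty_1,\dots,\infty_\ell$ and at $\Sigma_0$. It is complex at the other real places, so its group $\cO_E^1$ of units of relative norm one has rank $\ell$. For each $v\in\Sigma_0$, choose an embedding $\tau_v:E\to\Qp$ above $v$.

\begin{definition}\label{def:torus}
We say $E$ gives a \emph{Leopoldt torus} if the map $(\log_p\tau_v)_v:\cO_E^1\otimes\Qp\to\Qp^{\Sigma_0}$ is injective.
\end{definition}

The other choice of $\tau_v$ only changes the sign of a coordinate.

\begin{proposition}\label{prop:tori}
In cases (a) and (b) of Theorem A, a Leopoldt torus exists.
\end{proposition}

\begin{proof}
(a) We use the $p$-adic Waldschmidt--Masser theorem \cite{Wal}; see also \cite{Das}. It implies the following. If an $\ell\times s$ matrix $\mathcal M$ of $p$-adic logarithms of algebraic numbers has rank less than $\ell s/(\ell+s)$, then $a^t\mathcal Mb=0$ for some non-zero $a\in\Z^\ell$ and $b\in\Z^s$.

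Let $q\neq p$ be a prime that is totally split in $F_0$ and above which $B_0$ is split. By weak approximation, choose $m\in F_0$ that is a square at $\infty_1,\dots,\infty_\ell$ and $\Sigma_0$, a non-square wherever $B_0$ ramifies, and has valuations $(1,0,\dots,0)$ at the places above $q$. Then $E=F_0(\sqrt m)$ embeds in $B_0$. The valuations above $q$ show that the conjugates of $m$ are independent modulo squares in the Galois closure of $F_0$. So for each $v\in\Sigma_0$, some automorphism of $\overline\Q\subset\overline\Q_p$ acts by inversion on $\tau_v(\cO_E^1)$ and trivially on $\tau_{v'}(\cO_E^1)$ for $v'\ne v$.

Let $\mathcal M=(\log_p\tau_v(\varepsilon_i))$, for independent units $\varepsilon_1,\dots,\varepsilon_\ell\in\cO_E^1$. Suppose $a^t\mathcal Mb=0$ with $a,b\neq0$, and put $\varepsilon=\prod\varepsilon_i^{a_i}$. Then $\prod_v\tau_v(\varepsilon)^{b_v}$ is a root of unity. Choose $v$ with $b_v\ne0$ and apply the automorphism above. We find that $\tau_v(\varepsilon)^{2b_v}$ is a root of unity, which is false. Hence $\mathcal M$ has rank at least $\ell s/(\ell+s)$. This exceeds $\ell-1$ exactly when $s>\ell(\ell-1)$.

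(b) Choose a positive integer $m$ that is a square in $\Qp$, is not a square in $F_0$, and is exactly divisible by each prime below a ramified place of $B_0$. Then $E=F_0(\sqrt m)$ embeds in $B_0$ and is abelian over $\Q$. By Brumer's theorem \cite{Bru}, the logarithms of the $2s$ embeddings $E\to\Qp$ are jointly injective on $\cO_E^\times\otimes\Qp$. On $\cO_E^1$ they are the maps $\pm\log_p\tau_v$.
\end{proof}

\subsection{Coefficient modules}\label{sec:coeff}
First consider one place. Let $\Delta$ be the monoid of $\gamma=\sm abcd\in M_2(\Zp)$ with $a\in\Zp^\times$, $p|c$ and $\det\gamma\ne0$. It contains the Iwahori subgroup $I$ and the element $t=\diag(1,p)$. Let $\det_0$ be the unit part of the determinant. For even $k>0$, let $\Delta$ act on $\Zp\langle z\rangle$ by
\[
(\gamma f)(z)=j(\gamma,z)^{k/2}f\Big(\frac{b+dz}{a+cz}\Big),\qquad j(\gamma,z)=\frac{(a+cz)^2}{\det_0\gamma}.
\]
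Scalars in $\Zp^\times$ act trivially. The polynomials of degree at most $k$ form a submodule $V_k$, on which the action extends to all of $M_2(\Zp)\cap\mathrm{GL}_2(\Qp)$. Taking $\Zp$-duals gives an exact sequence of right $\Delta$-modules
\begin{equation}\label{eq:ses}
0\to\N_k\to\D_k\xrightarrow{\ \rho\ }V_k^\vee\to0 .
\end{equation}
Since $(\mu|t)(z^i)=p^i\mu(z^i)$, we have
\begin{equation}\label{eq:contract}
\N_k|t\subset p^{k+1}\N_k .
\end{equation}
The subring $\Zp[[pz]]$ is $\Delta$-stable. Hence so is the finite index submodule $\mathrm{Fil}^m\subset\D_k$ of those $\mu$ that send it into $p^m\Zp$.

For a tuple $k=(k_v)$, put $k_w=k_v$ for $w|v$. We now write $V_k$, $V_k^\vee$ and $\D_k$ for the (completed) tensor products over $w\in\Sigma$, with variables $z_w$. Then $\D_k[1/p]$ is the module $\D^Q_{\lambda,0}$ of \cite[\S3.2]{BW}. Let $U_w$ be the Hecke operator attached to $t$ at $w$, and let $U=\prod_{w\in\Sigma}U_w$.

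We use two results from \cite[\S3.5, Thm.\ 4.4]{BW}. The space $\hc{\bullet}(\D_k)[1/p]$ has slope decompositions for $U$. Moreover, if $\phi$ is a classical eigensystem over a finite extension $L/\Qp$ with
\begin{equation}\label{eq:small}
v_p(\phi(U_w))<k_w+1\quad\text{for all }w\in\Sigma,
\end{equation}
then $\rho$ induces an isomorphism of generalised eigenspaces $\hc{\bullet}(\D_k\otimes L)_\phi\cong\hc{\bullet}(V_k^\vee\otimes L)_\phi$. Condition \eqref{eq:small} is what is meant by \emph{$Q$-non-critical slope}.

\subsection{Derived operators}\label{sec:derived}
Put
\[
\nu=\Big\lfloor\frac{\log\max_vk_v}{\log p}\Big\rfloor,\qquad n=\tfrac12\min_vk_v .
\]
The power $p^\nu$ will clear all denominators, and we will calculate modulo $p^n$.

Let $A=\Zp\langle z_w:w\in\Sigma\rangle$. Let $R\subset A/p^n$ be the subring of series in which the coefficient of each monomial $\prod z_w^{i_w}$ is divisible by $p^{i_w}$ for every $w$. By the stability of $\Zp[[pz]]$, it is stable under the actions of weight $k$ and of weight $0$. It is contained in $V_k/p^n$. So if $M_k=\mathrm{Hom}(R,\Z/p^n)$, with the weight $k$ action, we have equivariant maps
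\[
\D_k\xrightarrow{\ \rho\ }V_k^\vee\longrightarrow M_k .
\]
A bar over a cohomology class will denote its image in $\hc{\bullet}(M_k)$.

\begin{lemma}
For $\gamma\in\Delta$, the image of $p^\nu\log_pj(\gamma,z_w)$ in $A/p^n$ lies in $R$.
\end{lemma}
\begin{proof}
For $i\geq1$, the coefficient of $z_w^i$ has valuation at least $\nu+i-v_p(i)$. If $i<p^{\nu+1}$, this is at least $i$. Otherwise $i>\max k_v$, and it is at least $i/2\geq n$.
\end{proof}

Let $\epsilon^2=0$. Multiplying the action of $\gamma$ at $w$ by $1+\epsilon p^\nu\log_pj(\gamma,z_w)$ gives actions on $A[\epsilon]$ and $R[\epsilon]$. This is the first order deformation of the weight at $w$. Dually, we get compatible self-extensions of $\D_k$ and of $M_k$.

\begin{definition}
Let $\delta_w:\hc{i}(\D_k)\to\hc{i+1}(\D_k)$ and $\delta_w:\hc{i}(M_k)\to\hc{i+1}(M_k)$ be the connecting maps of these extensions.
\end{definition}

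The operators $\delta_w$ commute with $\D_k\to M_k$, with all $U_{w'}$, and with all Hecke correspondences away from $\Sigma$. The rings $A$ and $R$ act on $\D_k$ and $M_k$ by multiplication. Up to sign, $\delta_w$ is cup product with the class $\xi_w$ of the cocycle $\gamma\mapsto p^\nu\log_pj(\gamma,z_w)$, pulled back from $\h^1(I,A)$ or $\h^1(I,R)$. In particular the $\delta_w$ anticommute.

\section{An integral lifting theorem}

\begin{theorem}\label{thm:lift}
For every neat $K$ and every degree $i$, we have
\[
U\cdot\hc{i}(V_k^\vee)\ \subset\ \rho\big(\hc{i}(\D_k)\big)+p^{1+\min k_v}\,\hc{i}(V_k^\vee).
\]
\end{theorem}

We lift at one place at a time. Fix $w\in\Sigma$. Let $P$ be a completed tensor product over $w'\ne w$ in which each factor is $\D_{k_{w'}}$ or $V^\vee_{k_{w'}}$, and put $H=\hc{i}(V_{k_w}^\vee\otimes P)$. Reducing the factors modulo $\mathrm{Fil}^m$ or $p^m$ writes each coefficient module below as an inverse limit of finite modules. Its cohomology is the inverse limit of the corresponding finite groups.

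\begin{lemma}\label{lem:Uprime}
There are an operator $U_w'$ and an idempotent $e_w$ on $H$, commuting with each other and with $U_w$, such that:
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] $U_wU_w'=p^{k_w+1}$;
\item[(ii)] $U_w'$ is invertible on $e_wH$ and topologically nilpotent on $(1-e_w)H$.
\end{itemize}
In particular $U_we_wH\subset p^{k_w+1}H$.
\end{lemma}

\begin{proof}
As the coefficients at $w$ are algebraic, the double cosets of $\sm0110$ and $\sm01p0$ define operators $T_s$ and $\Pi$ on $H$. They satisfy $T_s(T_s-p+1)=p$ and $\Pi^2=p^{k_w}$, and $U_w$ is their product. Let $U'_w$ be the product of $T_s-p+1$ and $\Pi$ in the opposite order. Then $U_wU'_w=U_w'U_w=p^{k_w+1}$. These operators act compatibly on the finite groups whose limit is $H$, so $e_w=\lim_m(U'_w)^{m!}$ exists and satisfies (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Let $\partial:H\to\hc{i+1}(\N_{k_w}\widehat\otimes P)$ be the connecting map of \eqref{eq:ses}. It is continuous and commutes with $U_w$. By \eqref{eq:contract}, on its target we have $U_w=p^{k_w+1}U_w^\sharp$, where $U_w^\sharp$ is defined using $p^{-k_w-1}t$ in place of $t$. By Lemma \ref{lem:Uprime}(i),
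\[
\partial U_w=p^{k_w+1}U_w^\sharp\partial=U_w^\sharp\,(\partial U_w)\,U_w' .
\]
Iterating gives
\[
\partial U_w=(U_w^\sharp)^m(\partial U_w)(U'_w)^m\qquad\text{for all }m .
\]
The map $p^{-k_w-1}t$ preserves the filtration on $\N_{k_w}$, so $U_w^\sharp$ preserves a basis of open subgroups of the target. Letting $m\to\infty$, we deduce that $\partial U_w$ vanishes on $(1-e_w)H$. Thus $U_w(1-e_w)H$ lies in the image of $\hc{i}(\D_{k_w}\widehat\otimes P)$, while $U_we_wH\subset p^{k_w+1}H$. The theorem follows by applying this at each place of $\Sigma$ in turn.
\end{proof}

\section{Geodesic cycles and $p$-adic regulators}\label{sec:cycles}

From now on, fix $E\subset B_0$ giving a Leopoldt torus. Choose $v_1,\dots,v_\ell\in\Sigma_0$ such that the maps $\log_p\tau_{v_i}$ are linearly independent on $\cO_E^1$. Choose one place $w$ above each $v\in\Sigma_0$, and call the other $\bar w$. Let $w_i$ be the chosen place above $v_i$, and put
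\[
\delta=\delta_{w_1}\cdots\delta_{w_\ell}.
\]

\subsection{A quadratic space}
Let $\cV=\{x\in B:\sigma(\bar x)=x\}$. This is a four-dimensional quadratic space over $F_0$, with form $\Nrd$ and pairing $(x,y)=\mathrm{Trd}(x\bar y)$. It has signature $(3,1)$ at each $\infty_i$ and is definite at the other real places. The action $g\cdot x=gx\sigma(g)^{-1}$ gives the standard identifications
\[
\mathrm{Spin}(\cV)=B^1,\qquad\mathrm{SO}(\cV)(F_0)=\{g\in B^\times:\Nrd(g)\in F_0^\times\}/F_0^\times .
\]
We identify the $i$th factor of $X$ with one sheet of the hyperboloid $\Nrd=-1$ in $\cV_{\infty_i}$.

Write $F=F_0(\sqrt D)$ and $E=F_0(\sqrt m)$, and let $E'=F_0(\sqrt m\sqrt D)\subset B$. Then $E'$ is a plane in $\cV$ with form $N_{E'/F_0}$, and it is positive definite at each $\infty_i$. The form on its orthogonal complement is a multiple of $N_{E/F_0}$. An element of $B^1$ fixes $1$ if and only if it lies in $B_0$, so the pointwise stabiliser of $E'$ is the norm one torus of $E$.

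For $v\in\Sigma_0$, identify $B_w=B_{0,v}$ with $M_2(\Qp)$ so that $E$ is diagonal. For $x\in\cV$, let $x_v\in M_2(\Qp)$ be its image in $B_w$ multiplied on the right by $t$. Identify $B_{\bar w}=B_{0,v}$ with $M_2(\Qp)$ by $g\mapsto(t^{-1}\bar gt)^{\top}$. In these coordinates, for $g\in B^1$ we have
\begin{equation}\label{eq:coords}
(g\cdot x)_v=g_w\,x_v\,g_{\bar w}^{\top},\qquad\det x_v=p\,\Nrd(x),
\end{equation}
and $E'_v$ consists of the diagonal matrices.

\begin{lemma}
There are $x,y\in E'$ such that $x^\perp$ and $y^\perp$ are anisotropic, and for all $v\in\Sigma_0$,
\[
x_v\in\diag(p^{10}\Zp^\times,\Zp^\times),\qquad y_v\in\diag(\Zp^\times,p\Zp^\times).
\]
\end{lemma}
\begin{proof}
Choose a place $\mathfrak r\nmid2p$ of $F_0$ inert in both $E$ and $F$. It splits in $E'$. At $\mathfrak r$, the plane $E'^\perp$ is anisotropic, and its non-zero values have valuations of a single parity. The space $x^\perp$ is the sum of $E'^\perp$ and a line whose form is a fixed multiple of $N_{E'/F_0}(x)$. So it is anisotropic if this norm has valuation of the appropriate parity at $\mathfrak r$. Both parities occur since $\mathfrak r$ splits in $E'$. Now use weak approximation.
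\end{proof}

Fix such $x$ and $y$. Note that $(x,y)\ne0$, since $p(x,y)$ is a unit at $v$.

\subsection{The choice of level}\label{sec:level}
At the finite places where $B$ ramifies, let $K$ be the whole (compact) local group. By shrinking $K$ away from these places and $p$, we arrange the following.
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(K1)] $K$ is neat.
\item[(K2)] $\Gamma=\cG(\Q)\cap K$ is contained in $B^1/\{\pm1\}$, and hence acts on $\cV$.
\item[(K3)] There is a place $\mathfrak l\nmid p$ of $F_0$, inert in $F$, such that $(g\cdot x,g'\cdot y)\ne-(x,y)$ for all $g,g'\in B^1_{\mathfrak l}$ with image in $K_{\mathfrak l}$.
\end{itemize}
For (K2), note that $\Gamma$ is finitely generated, so $\Nrd(\Gamma)\subset F^\times/F^{\times2}$ is finite. Each non-trivial class can be excluded at a place where it is not a square. Condition (K3) holds by continuity once $K_{\mathfrak l}$ is small enough.

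We also need an operator that kills dihedral forms. If $\pi^K\ne0$ and $\pi\cong\pi\otimes\eta$ for a Hecke character $\eta\neq1$, then $\eta$ is quadratic and unramified wherever $K$ is hyperspecial. There are finitely many such characters. Choose distinct places $\mathfrak q_\eta\nmid p\mathfrak l$, at which $K$ is hyperspecial, with $\eta(\mathfrak q_\eta)=-1$, and put
\[
T=\prod_\eta T_{\mathfrak q_\eta}^2 .
\]
Then $T$ kills $\pi^K$ for every dihedral $\pi$.

Finally, call $x'\in\cV$ a \emph{translate} of $x$ if $x'=g\cdot x$ for some $g\in B^1$ whose image lies in $K$ at $\Sigma$ and at $\mathfrak l$. Define translates of $y$ in the same way.

\subsection{Cycles with coefficients}
Let $u$ be a translate of $x$ or $y$. Let $X_u\subset X$ be the set of points orthogonal to $u$ at each $\infty_i$. It is a product of $\ell$ hyperbolic planes, and the normal vectors $u$ orient it. Let $\Gamma_u$ be the stabiliser of $u$ in $\Gamma$. Since $u^\perp$ is anisotropic, $Y_u=\Gamma_u\backslash X_u$ is a compact oriented $2\ell$-manifold, immersed in $\Gamma\backslash X\subset S_K$. Define
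\[
f_u=\prod_{v\in\Sigma_0}\Big((1,z_w)\,u_v\,(1,z_{\bar w})^{\top}\Big)^{k_v}\in V_k .
\]
In one variable, $V_k$ has the $\mathrm{SL}_2$-invariant pairing with $[z^i,z^{k-i}]=(-1)^ip^\nu\binom ki^{-1}$ and all other values zero. It is integral, as $v_p\binom ki\le\nu$. Using the product of these pairings, put $\mu_u=[f_u,-]\in V_k^\vee$. By \eqref{eq:coords}, both $f_u$ and $\mu_u$ depend equivariantly on $u$. If $u_v=\diag(u_1,u_2)$, the factor of $\mu_u$ at $v$ is given by
\begin{equation}\label{eq:moments}
z_w^iz_{\bar w}^i\longmapsto p^{2\nu}\binom{k_v}{i}^{-1}u_1^iu_2^{k_v-i},
\end{equation}
and it kills the other monomials.

\begin{definition}
For a translate $x'$ of $x$, let $[x']\in\hc{\ell}(V_k^\vee)$ be the Poincar\'e dual of the cycle $Y_{x'}$ with coefficient $\mu_{x'}$. Let
\[
\ev_y:\hc{2\ell}(V_k^\vee)\to\Zp
\]
be given by restricting to $Y_y$, evaluating on $f_y$, and integrating.
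\end{definition}

If $y'$ is a translate of $y$, then $y'_v\equiv\diag(*,0)\bmod p$ with $*$ a unit. Hence $f_{y'}\bmod p^n$ lies in $R$. In particular $\ev_y\bmod p^n$ factors through $\hc{2\ell}(M_k)$.

\begin{lemma}\label{lem:hecke}
\begin{itemize}\setlength{\itemsep}{0pt}
\item[(i)] There is $c\in\hc{\ell}(V_k^\vee)$ with $[x]=U^5c$.
\item[(ii)] We have $T[x]=\sum_im_i[x_i]$ for positive integers $m_i$ and translates $x_i$ of $x$, all independent of $k$. One of the $x_i$ is $x$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Regard $t$ as an element of $\cG(\A_f)$ supported at all places of $\Sigma$. Let $\Gamma'$ be the stabiliser of $x$ in $(B^1/\{\pm1\})\cap t^{-5}Kt^5$. Put $x_v^\circ=p^{-10}t^5x_vt^5$, a diagonal matrix with unit entries, and define $\mu^\circ$ from these matrices by \eqref{eq:moments}. Then $\mu^\circ|t^5=\mu_x$. Let $c$ be dual to the cycle
\[
\Gamma'\backslash X_x\to S_K,\qquad\zeta\mapsto(\zeta,t^{-5}),
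\]
with coefficient $\mu^\circ$. To apply $U^5$, we pull back to level $K\cap t^5Kt^{-5}$, translate by $t^5$, and push forward.

The stabiliser of $\diag(u_1,u_2)$ in $\mathrm{SL}_2\times\mathrm{SL}_2$ consists of the pairs
\begin{equation}\label{eq:stab}
\left(\begin{pmatrix}a&b\\c'&d\end{pmatrix},\begin{pmatrix}d&-c'u_1/u_2\\-bu_2/u_1&a\end{pmatrix}\right).
\end{equation}
For $x_v^\circ$, this pair lies in $I\times I$ when it is integral and $p$ divides $b$ and $c'$. Its class in $(I/(I\cap t^5It^{-5}))^2$ is given by $c'/a$ and $b/d$ modulo $p^6$, and these can be prescribed independently. By strong approximation for $\mathrm{Spin}(x^\perp)$, the group $\Gamma'$ therefore acts transitively on $K/(K\cap t^5Kt^{-5})$. Applying \eqref{eq:stab} to $x_v$ shows that $\Gamma_x\subset\Gamma'$, so the stabiliser of the trivial coset is $\Gamma_x$. Thus the pullback is the single cycle $\Gamma_x\backslash X_x$, and its translate is $Y_x$ with coefficient $\mu_x$.

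(ii) We have $T_{\mathfrak q}^2=[K\diag(\varpi_{\mathfrak q},\varpi_{\mathfrak q}^{-1})K]+(N\mathfrak q+1)$. So $T$ is a positive combination of cosets $gK$ with $g\in\prod_\eta B^1_{\mathfrak q_\eta}$, and the trivial coset occurs. By strong approximation for $B^1$, each is of the form $\gamma^{-1}K$ with $\gamma\in B^1$. Such a $\gamma$ carries the oriented submanifold $X_x$ with coefficient $\mu_x$ to $X_{\gamma\cdot x}$ with coefficient $\mu_{\gamma\cdot x}$, and $\gamma\cdot x$ is a translate of $x$.
\end{proof}

\subsection{The regulator formula}
Let $x'$ and $y'$ be translates of $x$ and $y$, and put $\theta=p\,y'\overline{x'}\in B$. At $w$ it is the product of $y'_v$ and the adjugate of $x'_v$. Therefore
\[
\theta_w\equiv\begin{pmatrix}\text{unit}&*\\0&0\end{pmatrix}\bmod p .
\]
So $\theta_w$ is conjugate under $I$ to $\diag(\alpha_v,\beta_v)$, with $\alpha_v\in\Zp^\times$ and $\beta_v\in p\Zp$. These eigenvalues depend only on $b=(x',y')\in F_0$, because
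\begin{equation}\label{eq:roots}
\alpha_v+\beta_v=pb,\qquad\alpha_v\beta_v=p^2\Nrd(x)\Nrd(y).
\end{equation}
We write them as $\alpha_v(b)$ and $\beta_v(b)$.

Suppose that $X_{x'}$ meets $X_{y'}$. As $\theta$ is not scalar, $x'$ and $y'$ are linearly independent. The intersection is therefore transverse, and is a product of $\ell$ oriented geodesics. The group $\Lambda=\Gamma_{x'}\cap\Gamma_{y'}$ acts on it freely by translations. The quotient is a component of $Y_{x'}\times_{S_K}Y_{y'}$, so is compact. Hence $\Lambda\cong\Z^\ell$, and $\Lambda\otimes\R$ is oriented.

Elements of $\Lambda$ commute with $\theta$. For $g\in\Lambda$, let $\chi_w(g)\in\Zp^\times$ be the square of its eigenvalue on the $\alpha_v$-eigenline of $\theta_w$. For a positively oriented basis $g_1,\dots,g_\ell$ of $\Lambda$, put
\[
\Reg(x',y')=\det\big(\log_p\chi_{w_i}(g_j)\big)_{i,j}\in\Zp .
\]
For $b\in F_0$, define
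\[
\mathcal R_b=\sum_i m_i\sum_\gamma\Reg(x_i,\gamma\cdot y).
\]
Here $\gamma$ runs over the classes in $\Gamma_{x_i}\backslash\Gamma/\Gamma_y$ such that $X_{x_i}$ meets $X_{\gamma\cdot y}$ and $(x_i,\gamma\cdot y)=b$. By compactness, there are finitely many terms in total as $b$ varies. The numbers $\mathcal R_b$ do not depend on $k$.

\begin{proposition}\label{prop:formula}
We have
\[
\ev_y\big(\delta\,\overline{T[x]}\big)\equiv\pm p^{\nu(\ell+2s)}\,\mathcal I(k)\pmod{p^n},\qquad\text{where}\quad
\mathcal I(k)=\sum_b\mathcal R_b\prod_{v\in\Sigma_0}\frac{\alpha_v(b)^{k_v+1}}{\alpha_v(b)-\beta_v(b)} .
\]
\end{proposition}

\begin{proof}
By transversality, the restriction of $[x_i]$ to $Y_y$ is dual to the fibre product $Y_{x_i}\times_{S_K}Y_y$. This is a disjoint union of tori $Z=\Lambda\backslash(X_{x'}\cap X_{y'})$, with $x'=x_i$ and $y'=\gamma\cdot y$ as above. Up to a sign depending only on $\ell$, the torus $Z$ contributes
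\[
\int_Z\big((\xi_{w_1}\cup\dots\cup\xi_{w_\ell})\cdot\mu_{x'}\big)(f_{y'})\in\Z/p^n
\]
to $\ev_y(\delta\overline{[x_i]})$.

The class $\xi_w$ comes from $\h^1(I,R)$, on which inner automorphisms act trivially. The image of $\Lambda$ at $w$ is conjugate under $I$ into the diagonal torus, where $j(g,z)$ is the constant $\chi_w(g)$. So $\xi_w|_Z$ is the scalar-valued class $p^\nu\log_p\chi_w$. The contribution of $Z$ is thus
\[
p^{\nu\ell}\,\Reg(x',y')\cdot\mu_{x'}(f_{y'}).
\]

Next, we claim that
\[
\mu_{x'}(f_{y'})=p^{2s\nu}\prod_v\ \sum_{i=0}^{k_v}\alpha_v^{k_v-i}\beta_v^i .
\]
Both sides are polynomials in the matrices $x'_v,y'_v$, invariant under $\mathrm{SL}_2\times\mathrm{SL}_2$ at each $v$. A generic pair of matrices can be simultaneously diagonalised by this group over $\overline\Q_p$, and for diagonal matrices the claim follows from \eqref{eq:moments}. Finally, sum each geometric series and use $\beta_v^{k_v+1}\equiv0\bmod p^n$.
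\end{proof}

\subsection{Non-vanishing}
Put $b_0=(x,y)$.

\begin{lemma}\label{lem:positive}
We have $\mathcal R_{b_0}\ne0$.
\end{lemma}

\begin{proof}
The plane $E'$ is positive definite at each $\infty_i$, so $X_x$ meets $X_y$, and $\Reg(x,y)$ occurs in the sum. For this pair, $\Lambda$ is commensurable with $\cO_E^1/\{\pm1\}$ and $\chi_w=\tau_v^{\pm2}$. So $\Reg(x,y)\ne0$ by the choice of $v_1,\dots,v_\ell$. We show that every term $\Reg(x',y')$ of $\mathcal R_{b_0}$ is a positive rational multiple of $\Reg(x,y)$.

The pairs $(x,y)$ and $(x',y')$ have the same Gram matrix. By Witt's theorem, some $g\in\mathrm O(\cV)(F_0)$ carries the first to the second. Composing with a reflection in a vector of $E'^\perp$, we may take $g\in\mathrm{SO}(\cV)(F_0)$, and we represent it in $B^\times$. Conjugation by $g$ carries $\theta$ to $\theta'$. It carries the stabiliser torus of $(x,y)$ to that of $(x',y')$, and so it identifies $\Lambda\otimes\Q$ with $\Lambda'\otimes\Q$, compatibly with the maps $\log_p\chi_w$. It remains to check that it preserves orientations.

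Fix $i$, and orient $\cV_{\infty_i}$. Let $\Xi$ be a generator of the Lie algebra of the stabiliser of $(x',y')$ at $\infty_i$. Up to a sign independent of the pair, $\Xi$ translates the geodesic positively if and only if the basis $(\zeta,x',y',\Xi\zeta)$ is positively oriented, for $\zeta$ on the geodesic. This condition is unchanged on replacing $\zeta$ by $-\zeta$, so it can be tested on either sheet of the hyperboloid. It is therefore preserved by all of $\mathrm{SO}(\cV_{\infty_i})$, including the elements that exchange the sheets.
\end{proof}

\begin{proposition}\label{prop:nonzero}
There are a congruence class $\mathcal K\subset(2\Z)^{\Sigma_0}$ and a constant $C$ such that $\ev_y(\delta\,\overline{T[x]})\ne0$ for every $k\in\mathcal K$ with positive entries and $\min k_v\ge C\log\max k_v$.
\end{proposition}

\begin{proof}
The function $\mathcal I$ on $(2\Z)^{\Sigma_0}$ is a linear combination of the characters $k\mapsto\prod_v\alpha_v(b)^{k_v}$. Suppose that $b$ and $b_0$ give the same character. Then $\alpha_v(b)=\pm\alpha_v(b_0)$, so $b=\pm b_0$ by \eqref{eq:roots}. But $-b_0$ does not occur, by (K3). By Lemma \ref{lem:positive} and linear independence of characters, there is $k_0$ with $\mathcal I(k_0)\ne0$.

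Let $\nu_0=v_p(\mathcal I(k_0))$, and let $\mathcal K$ be the class of $k_0$ modulo $2(p-1)p^{\nu_0+1}$. Then $v_p(\mathcal I(k))=\nu_0$ for all $k\in\mathcal K$. If $C$ is large, the hypothesis on $k$ gives $\nu(\ell+2s)+\nu_0<n$. We conclude by Proposition \ref{prop:formula}.
\end{proof}

\section{The dimension of the eigenvariety}

The weights in Proposition \ref{prop:nonzero} have positive density. So Theorem A follows from Proposition \ref{prop:tori} and the next result.

\begin{theorem}\label{thm:main}
Suppose that a Leopoldt torus exists. Let $K$ be as in \S\ref{sec:level}, and let $k$ be as in Proposition \ref{prop:nonzero}. Then there is a non-dihedral cuspidal $\pi$ of weight $k$ and level $K$, with a refinement $\tilde\pi$ of $Q$-non-critical slope, satisfying (i)--(iii) of Theorem A.
\end{theorem}

\subsection{Classical cohomology}\label{sec:classical}
Fix an isomorphism $\overline\Q_p\cong\mathbf C$, and let $L/\Qp$ be a sufficiently large finite extension. We recall some standard facts; see \cite{Har} when $B$ is split, and use Matsushima's formula and the Jacquet--Langlands correspondence otherwise.

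As $k\neq0$, the image of $\hc{\bullet}(V_k^\vee\otimes L)$ in cohomology without supports is accounted for by infinite-dimensional cuspidal representations $\pi$. A refinement $\tilde\pi$ is a choice of eigenvalue of each $U_w$ on $\pi_w^I$, and it determines an eigensystem $\phi$. The space $\pi_w^I$ has dimension $1$ or $2$, and in the second case the two eigenvalues have product $p^{k_w+1}$.

Call $\tilde\pi$ \emph{regular} if each chosen eigenvalue is simple. In that case, strong multiplicity one gives isomorphisms
\begin{equation}\label{eq:matsushima}
\hc{\ell+i}(V_k^\vee\otimes L)_\phi\otimes_L\mathbf C\ \cong\ (\pi_f^p)^{K^p}\otimes\mathbf C^{\binom\ell i},
\end{equation}
and these spaces vanish outside $0\le i\le\ell$. This holds at every tame level $K^p$, compatibly with the action of $\cG(\A_f^p)$ on the direct limit.

\subsection{Finding a classical point}

\begin{proposition}\label{prop:point}
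There is a non-dihedral cuspidal $\pi$, with a regular refinement $\phi$ satisfying \eqref{eq:small}, such that $\delta$ is non-zero on $\hc{\ell}(\D_k\otimes L)_\phi$.
\end{proposition}

\begin{proof}
Let $c$ be as in Lemma \ref{lem:hecke}. By Theorem \ref{thm:lift}, there is $\Phi\in\hc{\ell}(\D_k)$ with $\rho(\Phi)\equiv Uc$ modulo $p^n\hc{\ell}(V_k^\vee)$. Since $p^n$ kills $M_k$, we have $\overline{TU^4\Phi}=\overline{T[x]}$. Put
\[
\psi=\rho(\delta\Phi)\in\hc{2\ell}(V_k^\vee).
\]
By Proposition \ref{prop:nonzero}, we have $\ev_y(TU^4\psi)\not\equiv0\bmod p^n$. Now consider the operator
\[
\Theta=\prod_{w\in\Sigma}\big(U_w^2-p^{k_w+1}\big)^2(1-e_w)
\]
on $\hc{2\ell}(V_k^\vee)$. By Lemma \ref{lem:Uprime}, $\Theta\equiv U^4\bmod p^n$. Hence $\ev_y(T\Theta\psi)$ is a non-zero element of $\Zp$.

As $Y_y$ is compact, $\ev_y$ factors through cohomology without supports. So there is a cuspidal $\pi$, with a refinement $\phi$, such that the $\phi$-component $T\Theta\psi_\phi$ is non-zero. We read off the required properties.
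\begin{itemize}\setlength{\itemsep}{0pt}
\item $T$ does not kill $\pi^K$, so $\pi$ is not dihedral.
\item The eigenvalues of $U_w$ and $U_w'$ are integral, with product $p^{k_w+1}$. Since $1-e_w$ is non-zero on the $\phi$-part, the eigenvalue of $U'_w$ is not a unit. This gives \eqref{eq:small}.
\item If $\phi(U_w)$ were a double eigenvalue, its square would be $p^{k_w+1}$, and $(U_w^2-p^{k_w+1})^2$ would kill $\pi_w^I$. So $\phi$ is regular.
\end{itemize}
Finally, by the slope decomposition, the $\phi$-part is a direct summand of $\hc{\bullet}(\D_k\otimes L)$. The projection to it commutes with $\delta$ and $\rho$, so $\rho(\delta\Phi_\phi)=\psi_\phi\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:local}
Let $\pi$ and $\phi$ be as in Proposition \ref{prop:point}. We now allow any tame level $K^p$ such that $r=\dim(\pi_f^p)^{K^p}$ is non-zero. Put $H^\bullet=\hc{\bullet}(\D_k\otimes L)_\phi$. By the classicality theorem, it is described by \eqref{eq:matsushima}.

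\emph{Proof of (iii).} In the limit over tame levels, $H^\ell$ and $H^{2\ell}$ both become the irreducible representation $\pi_f^p$. The map $\delta$ between them is equivariant and non-zero, so it is an isomorphism at every level. Let $\bigwedge$ be the exterior algebra over $L$ on $\delta_{w_1},\dots,\delta_{w_\ell}$, and consider the map
\[
\textstyle\bigwedge\otimes_LH^\ell\to H^\bullet .
\]
Every non-zero submodule of the source meets $\delta\otimes H^\ell$, so the map is injective. Both sides have dimension $2^\ell r$, so it is an isomorphism.

\emph{Proof of (i).} Let $\cO=L[[X_w:w\in\Sigma]]$ be the completed local ring of $\cW^Q$ at $k$. We choose the coordinates so that the universal weight at $w$ is $j\mapsto j^{k_w/2}\exp(p^\nu X_w\log_pj)$.

Near $k$, overconvergent cohomology of bounded slope is computed by a bounded complex of finite projective modules, compatibly with base change. The Hecke algebra acts on this complex up to homotopy (see \cite[\S3]{Han} and \cite[\S\S3.5, 5.2]{BW}). Complete at $k$, split off the $\phi$-part, and pass to a minimal model. We obtain a complex
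\[
\mathcal C=H^\bullet\otimes_L\cO,
\]
and the completed local ring $\mathbf T$ of $\cE^Q$ at $\tilde\pi$ is an $\cO$-subalgebra of $\mathrm{End}_{\cO}(\h^\bullet(\mathcal C))$. By the definition of $\delta_w$, the linear part of the differential of $\mathcal C$ is $\sum_wX_w\delta_w$.

Let $\Sigma'=\Sigma\setminus\{w_1,\dots,w_\ell\}$ and $\mathcal C'=\mathcal C/(X_w:w\in\Sigma')$. Filter $\mathcal C'$ by powers of the maximal ideal. The first page of the resulting spectral sequence is $H^\bullet\otimes L[X_{w_1},\dots,X_{w_\ell}]$ with differential $\sum_iX_{w_i}\delta_{w_i}$. By (iii), this is a sum of $r$ Koszul complexes. Hence $\mathcal C'$ has cohomology only in degree $2\ell$, where it has dimension $r$.

We now restore the variables $X_w$, for $w\in\Sigma'$, one at a time. Suppose that $\mathcal C''$ is a complex of finite free modules, and that $\mathcal C''/X_w$ has cohomology only in degree $2\ell$. Since $\h^i(\mathcal C'')/X_w$ injects into $\h^i(\mathcal C''/X_w)$, Nakayama's lemma gives the same for $\mathcal C''$. The vanishing of $\h^{2\ell-1}(\mathcal C''/X_w)$ shows that $X_w$ acts injectively on $\h^{2\ell}(\mathcal C'')$.

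So $\mathcal C$ has cohomology only in degree $2\ell$, and $(X_w)_{w\in\Sigma'}$ is a regular sequence on $\h^{2\ell}(\mathcal C)$ with quotient of dimension $r$. It follows that $\h^{2\ell}(\mathcal C)$ is free of rank $r$ over $\cO'=L[[X_w:w\in\Sigma']]$. Therefore
\[
\cO'\subset\mathbf T\subset M_r(\cO').
\]
Thus $\mathbf T$ is finite and torsion-free over $\cO'$. Each of its irreducible components has dimension $\dim\cO'=2s-\ell=\dim\cW^Q-\ell$, which proves (i).

\emph{Proof of (ii).} By the choice of $K$, the representation $\pi$ is trivial at the finite places where $B$ ramifies. At the other places prime to $p$, take the level of its new vector. Then $r=1$, so $\mathbf T=\cO'$ is a power series ring. \qed

\begin{remark}
Suppose that $F$ is not CM and $s=[F_0:\Q]$. Then classical points are not Zariski-dense in the components above. Indeed, $S_K$ is compact, and non-zero classical cohomology forces equal weights at complex conjugate embeddings. For each $v$, some isomorphism $\overline\Q_p\cong\mathbf C$ makes $w$ and $\bar w$ conjugate. So all classical points lie over the $s$-dimensional locus $k_w=k_{\bar w}$, whereas $2s-\ell>s$. In this case Theorem A computes the dimension of families that are not classical.
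\end{remark}

\end{document}
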